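# Variance Reduction via Entropic Dual Averaging: The Oracle Complexity of Large Nonsmooth Convex Finite Sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimization of an average of $n$ convex $1$-Lipschitz functions over the unit ball of $\mathbb R^d$. When $n$ exceeds a fixed power of $d$, we determine the randomized oracle complexity at every accuracy $\epsilon$. Up to logarithmic factors it is
$$\min\Big\{\frac1{\epsilon^2},\ \ n+\Big(\frac{nd}{\epsilon^2}\Big)^{1/3},\ \ n\sqrt d\Big\}.$$
The last two terms are attained by a new algorithm, *Variance Reduction via Entropic Dual Averaging* (VREDA), which uses only values and subgradients. They improve on the $\tilde O(n+\sqrt n/\epsilon)$ bound of accelerated variance reduction, which needs proximal operators, and on the $\tilde O(nd)$ bound of cutting-plane methods. The matching lower bound holds for every randomized algorithm, even one with proximal operators, as soon as $n\ge d$.

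## 1 Introduction

We consider the problem
$$\min_{\|x\|\le 1}\ F(x):=\frac1n\sum_{i=1}^n f_i(x),\tag{P}$$
where each $f_i:\mathbb R^d\to\mathbb R$ is convex and $1$-Lipschitz, and $n$ is large. It covers support vector machines, least absolute deviation, structured prediction and sample average approximations of stochastic programs. We ask how many component evaluations are needed to solve (P) to accuracy $\epsilon$. The stochastic subgradient method uses $O(\epsilon^{-2})$. Two lines of work do better when $\epsilon$ is small.

**Exploiting the finite-sum structure.** Variance reduction (Johnson and Zhang, 2013) was designed for smooth components. Given proximal operators, one can smooth the $f_i$ and apply an accelerated method, at a cost of $\tilde O(n+\sqrt n/\epsilon)$ calls (Allen-Zhu, 2017). Woodworth and Srebro (2016) proved this optimal when the dimension may grow with $n$ and $1/\epsilon$.

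Song, Wright and Diakonikolas (2021) sought an accuracy-dependent term that does not grow with $n$. For linear predictors, their method VRPDA² takes $\tilde O(n+D^2/\epsilon)$ iterations, where $D$ is a primal-dual distance. For the hinge and absolute losses the dual part of $D^2$ can be of order $n$, and the best rescaling then gives $\sqrt n/\epsilon$ again.

**Exploiting the dimension.** Cutting-plane methods need $\tilde O(d)$ subgradients of $F$, hence $\tilde O(nd)$ component calls (Nemirovski and Yudin, 1983; Lee et al., 2015). Dong et al. (2022) improve this when each component depends on few coordinates. For function-value queries, Zhang et al. (2026) report a bound of order $d^2+nd$. Clarkson's (1995) sampling method for programs with many constraints also makes about $d$ passes over the data.

**Table 1.** Component calls needed for (P), without logarithmic factors.

| Result | Oracle | Calls | Restriction |
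|---|---|---|---|
| Stochastic subgradient | subgradient | $\epsilon^{-2}$ | none |
| Cutting planes | subgradient | $nd$ | none |
| Allen-Zhu (2017) | proximal | $n+\sqrt n/\epsilon$ | none |
| Song et al. (2021) | proximal | $n+\sqrt n/\epsilon$ | linear predictors |
| **Theorem 1** (upper bound) | subgradient | $n+\min\{(nd/\epsilon^2)^{1/3},n\sqrt d\}$ | $n\ge d^{O(1)}$ |
| **Theorem 2** (lower bound) | both | $n+\min\{(nd/\epsilon^2)^{1/3},n\sqrt d\}$ | $n\ge d$, $\epsilon\le n^{-1/2}$ |

**Our contributions.** We show that the two kinds of structure can be used together, and that the resulting rate is optimal. For $n\ge d^{C_*}$, with $C_*$ an absolute constant, the complexity of (P) has four regimes:
$$
\tilde\Theta(1)\cdot\begin{cases}
\epsilon^{-2}, & n^{-1/2}\le\epsilon,\\
n, & \sqrt d/n\le\epsilon\le n^{-1/2},\\
(nd/\epsilon^2)^{1/3}, & d^{-1/4}/n\le\epsilon\le\sqrt d/n,\\
n\sqrt d, & \epsilon\le d^{-1/4}/n.
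\end{cases}
$$
At $\epsilon=1/n$, for example, $\tilde\Theta(d^{1/3})$ passes are necessary and sufficient, whereas the earlier methods in Table 1 use about $d$. For such $n$, proximal operators save at most logarithmic factors over subgradients.

**Comparison to lower bounds.** The instances of Woodworth and Srebro have dimension about $\epsilon^{-3}n^{-1/2}$, which is at least $\sqrt n/\epsilon$ in their range $\epsilon\le n^{-1/2}$. Our middle term equals $d^{1/3}(\sqrt n/\epsilon)^{2/3}$, so it is smaller than their bound exactly when $d<\sqrt n/\epsilon$. The two results are therefore consistent.

Song et al. also asked for lower bounds for linear predictors. With known losses, reading the $n$ data vectors reveals such an instance, so a superlinear bound on calls would have to restrict the algorithm. We treat general components and unrestricted algorithms.

**Our techniques.** Each round moves the iterate a fraction $1/T$ of the way toward a target $z$, which minimizes an estimate function. Components are linearized at the new iterate, as in Nesterov and Shikhman (2015) and Cutkosky (2019). The main difficulty is a component that becomes relevant without warning, since finding it can take a full pass.

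We therefore keep a log-concave distribution centered at the iterate, and probe every component at a few samples from it. A component that escapes the probes but matters after the step must have moved by about one standard deviation. It is then violated at $z$ by about $T$ standard deviations.

We construct a potential of range $\tilde O(d)$ that gains about $T$ from each such component. By Lipschitz continuity, a violation of size $V$ can instead be used to gain $dV^2$. The better of the two gains is at least $\sqrt{Td}\,V$. The violations thus total $\tilde O(\sqrt{d/T})$, and averaging over $T$ rounds leaves an error of $\tilde O(\sqrt d/T^{3/2})$ in $nF$.

Several ingredients are borrowed. The estimate function comes from dual averaging (Nesterov, 2009; Song et al., 2021). The distributions are those of the entropic barrier and simulated annealing (Kalai and Vempala, 2006; Bubeck and Eldan, 2015; Abernethy and Hazan, 2016). Their support is defined by Clarkson-type sampling, and an inner loop makes central cuts as in Bertsimas and Vempala (2004). The lower bound combines parallel chains (Woodworth and Srebro, 2016), random placement of links (Carmon et al., 2021), and a variant of the wall of Bubeck et al. (2019).

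## 2 Notation and Preliminaries

We write $\|\cdot\|$ for the Euclidean norm, $\mathcal B$ for the unit ball, and $t_+=\max\{t,0\}$. Let $S=nF$, and let $x^*$ minimize $S$ on $\mathcal B$. Throughout, $0<\epsilon\le 1/2$ and
$$L=\lceil C_0\log(2nd/\epsilon)\rceil,\qquad \Gamma=(dL)^{C_1},$$
where $C_0$ and $C_1$ are sufficiently large absolute constants. The letters $c,C$ denote positive absolute constants that do not depend on $C_0$ or $C_1$. Tildes hide powers of $L$.

**Problem definition.**

**Assumption 1.** Each $f_i$ is convex and $1$-Lipschitz. A call at $(i,x)$ returns $f_i(x)$ and a subgradient of $f_i$ at $x$ that depends only on $(i,x)$.

A *proximal* call also returns $\arg\min_y\{f_i(y)+\|y-x\|^2/(2\eta)\}$ for a chosen $\eta>0$. The minimum may be taken over $\mathbb R^d$ or over $\mathcal B$. An algorithm *solves* (P) if, on every instance, it outputs $x\in\mathcal B$ with $F(x)-F(x^*)\le\epsilon$ with probability at least $2/3$.

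**Certificates.** We measure progress in both the primal and the dual.

**Definition 1.** A *certificate of scale $\Delta$* consists of a point $x_{\rm in}\in\mathcal B$ and $1$-Lipschitz affine functions $\ell_i\le f_i$ such that
$$S(x_{\rm in})-S(x^*)\le\Delta,\qquad \sum_i (f_i-\ell_i)(x^*)\le\Delta .$$

Given a certificate, put
$$D_i=f_i-\ell_i,\qquad h=\Big(\sum_i\ell_i-S(x_{\rm in})+2\Delta\Big)_+,\qquad P=h+\sum_iD_i .$$
Each $D_i$ is nonnegative, convex and $2$-Lipschitz. Moreover $P\ge S-S(x_{\rm in})+2\Delta$, with equality at $x^*$. Writing $P^*=P(x^*)$ and $D^*=\sum_iD_i(x^*)$, we get
$$S(x)-S(x^*)\le P(x)-P^*,\qquad 0\le P^*\le2\Delta,\qquad 0\le D^*\le\Delta.\tag{1}$$

**Auxiliary results.** For a log-concave distribution $\pi$ with mean $m$ and covariance $\Sigma$, let $s(w)=(w^\top\Sigma w)^{1/2}$.

**Definition 2.** A point $x$ is *central* for $\pi$ if $|\langle w,x-m\rangle|\le L^{-2}s(w)$ for all $w$.

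The facts we need about log-concave distributions are Lemmas 10–12 in Appendix C.

## 3 Variance Reduction via Entropic Dual Averaging

The origin and the linearizations of the $f_i$ there form a certificate of scale $2n$. VREDA repeats a *phase* that halves the scale, until $\Delta\le n\epsilon$. We assume $n\ge\Gamma^5$, and otherwise use a cutting-plane method. The parameters of a phase are
$$\delta=\frac{\Delta}{L^3},\qquad \beta=\frac d\delta,\qquad \tau=\frac{\Delta}{\Gamma^2},\qquad T=1+\Big\lceil\min\big\{\sqrt d,\ (d/\delta^2)^{1/3}\big\}\Big\rceil .$$

A phase fixes a convex body $K\subseteq\mathcal B$. It maintains an iterate $\bar x$, a set $E$ of watched components, a vector $\theta$, and explicit nonnegative convex functions $\hat D$, $A$ and $W$. These define an estimate function $\psi$ and a distribution $\pi$:
$$M(z)=\beta\big(h(z)+\hat D(z)\big)+A(z)+\tfrac d2\|z\|^2,\qquad \psi(z)=M(z)+\langle\theta,z-\bar x\rangle,\qquad \mu=\min_{\mathcal B}\psi,$$
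$$\pi(dy)\ \propto\ e^{\langle\theta,y\rangle-W(y)}\,1_K(y)\,dy .$$

**Cuts.** For a target $z\in\mathcal B$, let $x(z)=\bar x+(z-\bar x)/T$. Let $e_i\le D_i$ be the linearization of $D_i$ at $z$ if $i\in E$, and at $x(z)$ if $i\notin E$. Put $V_i=e_i(z)$. In both cases
$$D_i(x(z))\le(1-1/T)D_i(\bar x)+V_i/T.\tag{2}$$
An index $i\notin E$ is *light* if $0\le V_i\le4T\tau$, and a *surprise* if $V_i>4T\tau$. The full and sampled cuts are
$$g_z=\sum_{i\in E}e_i+\sum_{i\text{ light}}e_i,\qquad \hat g_z=\sum_{i\in E}e_i+\Gamma\sum_{i\in R,\ i\text{ light}}e_i .$$
Here $R$ is a fresh random set that contains each index independently with probability $1/\Gamma$. The function $\hat D$ is the maximum of $0$ and the sampled cuts made so far.

**Packets.** A *scan* computes the $V_i$ in a uniformly random order. After $k$ indices, a *packet* is a set $J$ of surprises already seen whose total $V=\sum_{i\in J}V_i$ satisfies
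$$V\ge\delta\max\Big\{\frac1d,\frac{k}{nL^2}\Big\},\qquad\text{and either }|J|=1\text{ or }V\le\frac{2\delta}d .$$
For a packet, let $e=\sum_{i\in J}e_i$, $w=\nabla e$, and
$$\lambda=\min\big\{d/\Delta,\ L^{-3}\max\{T/V,\sqrt{Td}\}\big\}.$$
Let $\hat s$ be the latest estimate of $s$ from Algorithm 2. To *absorb* the packet, add $J$ to $E$ and apply the first rule that fits.

- **(U1)** If $|J|=1$ and $V\ge\sqrt{T/d}$, set $A\leftarrow A+\lambda e_+$.
- **(U2)** If $\hat s(w)\le100LV/T$, set $A\leftarrow A+\lambda e_+$ and $\theta\leftarrow\theta-\lambda w$.
- **(U3)** Otherwise, set $W\leftarrow W+\lambda(e-LV/T)_+$.

Rule (U1) uses the Euclidean regularizer, and (U2) uses the spread of $\pi$. Rule (U3) handles the case in which $\pi$ has widened in direction $w$ since it was last probed.

---

**Algorithm 1. One phase of VREDA**

1. Put each index in $R_0$ independently with probability $1/(L\Gamma^2)$. Let $K=\{y\in\mathcal B: D_i(y)\le\tau/2\text{ for all } i\in R_0\}$.
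2. Set $E=\emptyset$, $\theta=0$ and $\hat D=A=W=0$. Let $\bar x$ be central for $\pi$.
3. *(Start of a round.)* Draw $L$ probes from $\pi$. Add to $E$ every $i$ with $D_i>\tau$ at some probe.
4. Obtain $z$ from Algorithm 2 and scan. As soon as a packet appears, absorb it and repeat this step.
5. *(The scan ended without a packet.)* Set $x_{\rm out}\leftarrow\bar x$, and then $\bar x\leftarrow x(z)$.
6. Compute $\mu$ with the new $\bar x$. If $\beta P(x_{\rm out})-\mu>Ld$, go to Step 3.
7. Find a probability vector $p$ on the affine pieces of $\hat D$ such that replacing $\hat D$ by their $p$-average leaves $\mu$ unchanged. Draw one piece from $p$.
8. Replace $\ell_i$ by $\ell_i+e_i$ for each term $e_i$ of the corresponding full cut. (The zero piece has no terms.) Return $x_{\rm out}$ and $(\ell_i)$.

---

**Algorithm 2. Centering**

1. From samples of $\pi$, compute $\hat m$ and $\hat\Sigma$ with $|\langle w,\hat m-m\rangle|\le L^{-4}s(w)$ for all $w$ and $0.9\Sigma\preceq\hat\Sigma\preceq1.1\Sigma$. Define $\hat s(w)=(w^\top\hat\Sigma w)^{1/2}$, $\|u\|_\circ=(u^\top\hat\Sigma^{-1}u)^{1/2}$ and
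$$Q(z)=\psi(z)+TL^{-4}\big(\|x(z)-\hat m\|_\circ-L^{-3}\big)_+ .$$
2. Let $\xi=L^{-9}$ and $q=\min_{\mathcal B}Q$. Choose $z$ central for the density proportional to $e^{-dQ/\xi}$ on $\mathcal B$. Set $\hat D\leftarrow\max\{\hat D,\hat g_z\}$. Repeat this step until the updated $Q$ satisfies $Q(z)\le q+11\xi$.
3. Let $v$ maximize $\min_{u\in\mathcal B}\mathcal L(u,v)$ subject to $\hat s(v)\le L^{-4}$, where
$$\mathcal L(u,v)=\psi(u)+T\langle v,x(u)-\hat m\rangle-TL^{-3}\hat s(v).$$
Set $\theta\leftarrow\theta+v$. If $\hat s(v)\le L^{-4}/2$, return $z$. Otherwise go to Step 1.

---

The vector $p$ in Algorithm 1 exists by the minimax theorem. Algorithm 2 looks only at the components in $R_0$, $R$ and $E$, so it is cheap when $n$ is large. Our main upper bound is proved in Appendix A.

**Theorem 1.** *There is an absolute constant $C_*$ such that, under Assumption 1, VREDA solves (P) with*
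$$\tilde O\Big(n+\min\big\{(nd/\epsilon^2)^{1/3},\ n\sqrt d\big\}+d^{C_*}\Big)$$
*calls. All calls are at points of $\mathcal B$, and none is proximal.*

**Remark 1.** For $G$-Lipschitz components on a ball of radius $\rho$, replace $\epsilon$ by $\epsilon/(G\rho)$. A Lipschitz regularizer can be added to every component. Arithmetic cost is discussed in Appendix D.

## 4 A Matching Lower Bound

The hard instance hides $j$ chains of length $T$ among components that otherwise look alike. Let $\kappa^2=C\log(2nd)/d$ with $C$ large, and suppose that
$$n\ge d,\qquad T^2j\kappa^2\le1/8.\tag{3}$$
The *labels* are the pairs $(t,a)$ with $1\le t\le T$ and $1\le a\le j$. Choose uniformly random orthonormal vectors $v_{t,a}$. Independently, choose a uniformly random injection $\iota$ from the labels to $\{1,\dots,n\}$.

Put $b=1/\sqrt{Tj}$ and $r=\kappa\sqrt{Tj}$. For a set $I$ of labels, define the *wall*
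$$\omega_I(x)=\max\{\langle u,x\rangle:\ \|u\|\le1,\ |\langle u,v_\alpha\rangle|\le\kappa\text{ for all }\alpha\in I\}.$$
Write $\omega$ when $I$ contains every label. The *links* are
$$\phi_{1,a}(x)=\tfrac12\big(b-\langle v_{1,a},x\rangle\big),\qquad \phi_{t,a}(x)=\tfrac12\langle v_{t-1,a}-v_{t,a},x\rangle-2\kappa r\quad(t\ge2).$$
The components are
$$f_i=\begin{cases}\max\{0,\ \omega-r,\ \phi_\alpha\},& i=\iota(\alpha),\\ \max\{0,\ \omega-r\},&\text{otherwise.}\end{cases}\tag{4}$$
The oracle returns the subgradient of least norm. The wall hides each link until its predecessor has been found, and locating it then takes $\Omega(n)$ calls. Appendix B turns this into the following bound.

**Theorem 2.** *Let $n\ge d$ and $L_0=\log(2nd)$. Every randomized algorithm that solves (P), even with proximal calls at arbitrary points of $\mathbb R^d$, makes in the worst case*
$$\Omega\bigg(\min\bigg\{\frac1{\epsilon^2},\ n+\min\Big\{\Big(\frac{nd}{L_0\epsilon^2}\Big)^{1/3},\ n\sqrt{\frac d{L_0}}\Big\}\bigg\}\bigg)$$
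*calls.*

Theorems 1 and 2, together with the stochastic subgradient method, give the characterization.

**Corollary 1.** *For $n\ge d^{C_*}$, the randomized complexity of (P), with or without proximal calls, is*
$$\tilde\Theta\big(\min\{\epsilon^{-2},\ n+(nd/\epsilon^2)^{1/3},\ n\sqrt d\}\big).$$

**Remark 2.** For minimizing $F+\frac\sigma2\|\cdot\|^2$ over $\mathbb R^d$ with $\sigma\epsilon\le1/16$, the corollary holds with $\epsilon^2$ replaced by $\sigma\epsilon$.

For the upper bound, a point with error $\epsilon'\le1/(2\sigma)$ is within $\sqrt{2\epsilon'/\sigma}$ of the minimizer, and the regularizer is $O(1)$-Lipschitz on the ball of that radius around it. Halving the error is therefore an instance of (P) with accuracy $\Theta(\sqrt{\sigma\epsilon'})$. We start at the origin, repeat each stage logarithmically often, and keep the best output. The bound $O(1/(\sigma\epsilon))$ comes from the stochastic subgradient method.

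For the lower bound, scale (4) to radius $\sqrt{\epsilon/\sigma}$. The regularizer is then $\epsilon/2$ at the point $x^*$ of Appendix B, and Lemma 9 applies to outputs anywhere in $\mathbb R^d$. The linear instance at the end of Appendix B applies with $2\sqrt{\sigma\epsilon}$ in place of $\epsilon$.

## 5 Discussion

We have determined the oracle complexity of nonsmooth convex finite sums, up to logarithmic factors, when $n$ is polynomially larger than $d$. The exponent $C_*$ is large and we have not optimized it, so VREDA is not offered as a practical method.

The range $n<d^{C_*}$ remains open. A natural guess is that the additive $d^{C_*}$ can be replaced by $d$, but we have no proof of this. Our hard components are not linear predictors, so the optimal running time for the problem of Song et al. is also not settled here.

## References

- J. Abernethy and E. Hazan. Faster convex optimization: Simulated annealing with an efficient universal barrier. *ICML*, 2016.
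- Z. Allen-Zhu. Katyusha: The first direct acceleration of stochastic gradient methods. *STOC*, 2017.
- D. Bertsimas and S. Vempala. Solving convex programs by random walks. *J. ACM*, 2004.
- S. Bubeck and R. Eldan. The entropic barrier: A simple and optimal universal self-concordant barrier. *COLT*, 2015.
- S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford. Complexity of highly parallel non-smooth convex optimization. *NeurIPS*, 2019.
- Y. Carmon, A. Jambulapati, Y. Jin and A. Sidford. Thinking inside the ball: Near-optimal minimization of the maximal loss. *COLT*, 2021.
- K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
- A. Cutkosky. Anytime online-to-batch, optimism and acceleration. *ICML*, 2019.
- S. Dong, H. Jiang, Y. T. Lee, S. Padmanabhan and G. Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. *NeurIPS*, 2022.
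- R. Johnson and T. Zhang. Accelerating stochastic gradient descent using predictive variance reduction. *NIPS*, 2013.
- A. T. Kalai and S. Vempala. Simulated annealing for convex optimization. *Math. Oper. Res.*, 2006.
- Y. T. Lee, A. Sidford and S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. *FOCS*, 2015.
- L. Lovász and S. Vempala. Fast algorithms for logconcave functions: Sampling, rounding, integration and optimization. *FOCS*, 2006.
- L. Lovász and S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms*, 2007.
- A. Nemirovski and D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.
- Y. Nesterov. Primal-dual subgradient methods for convex problems. *Math. Program.*, 2009.
- Y. Nesterov and V. Shikhman. Quasi-monotone subgradient methods for nonsmooth convex minimization. *J. Optim. Theory Appl.*, 2015.
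- C. Song, S. J. Wright and J. Diakonikolas. Variance reduction via primal-dual accelerated dual averaging for nonsmooth convex finite-sums. arXiv:2102.13643, 2021.
- B. Woodworth and N. Srebro. Tight complexity bounds for optimizing composite objectives. *NIPS*, 2016.
- H. Zhang, W. Wu, C. Zhang, C. Zheng, Y. Li, C. Fang, H. Li and Z. Lin. Colombo: A frontier-to-frontier autoresearch system for oracle-based optimization. arXiv:2611.23080, 2026.

## Appendix A. Omitted Proofs from Section 3

Fix a phase with $\Delta\ge n\epsilon$ and $n\ge\Gamma^5$. Then $\tau\ge\epsilon$, $T\ge2$ and $T^2\le9d$.

"With high probability" means with conditional probability at least $1-e^{-cL}$, given the past. We apply this to the first $\Gamma$ samples, estimates, cuts and scans, and to each component in each of the first $TL^5$ rounds. These are at most $n^2$ events, so all of them hold except with probability $O(1/L)$. We assume that they do, and we will show that no further ones occur. By Lemma 12, samples may be treated as exact.

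Bars denote values at the start of the current round. The potential is
$$\Phi=\mu+T\big(H(\theta)-\bar H\big),\qquad H(\theta)=-\log\int_Ke^{\langle\theta,y-\bar x\rangle-W(y)}\,dy .$$

We begin with the body $K$ and the probes.

**Lemma 1.** *With probability $1-O(1/L)$, the body $K$ contains $x^*$ and a ball of radius $\epsilon/16$, and a separation query for $K$ costs at most $n/\Gamma$ calls. Moreover, every $y\in K$ has $D_i(y)>\tau$ for at most $\Gamma^3$ indices.*

*Proof.* At most $4\Gamma^2$ indices have $D_i(x^*)>\tau/4$, so $R_0$ avoids them with probability at least $1-4/L$. In that case $K$ contains every point of $\mathcal B$ within $\epsilon/8$ of $x^*$. A Chernoff bound gives $|R_0|\le n/\Gamma$.

Fix an $\epsilon/8$-net of $\mathcal B$ of size at most $e^{dL}$. Suppose that $y\in K$ violates the last claim, and let $y'$ be the nearest net point. Then $\{i:D_i(y')>3\tau/4\}$ has more than $\Gamma^3$ elements and is disjoint from $R_0$. This happens for some net point with probability at most $e^{dL-\Gamma/L}$. ∎

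**Lemma 2.** *With high probability, the following holds throughout a round in which $\bar x$ is central for $\bar\pi$. For every target $z$ and every $i\notin E$,*
$$e_i(\bar x)\ge-\frac{V_i}{T-1},\qquad e_i(\bar x)+\frac{\bar s(\nabla e_i)}{20}\le\tau .$$
*Consequently, a light index has $|e_i(\bar x)|\le8\tau$ and $\bar s(\nabla e_i)\le180\tau$. A packet has $e(\bar x)\le V/(4T)$ and $\bar s(w)\le45V/T$.*

*Proof.* The first inequality restates $e_i(x(z))=D_i(x(z))\ge0$.

An index with $\bar\pi(D_i>\tau)\ge1/4$ escapes all probes with probability at most $(3/4)^L$. We may therefore assume $\bar\pi(e_i>\tau)<1/4$ for $i\notin E$. Lemma 10(a) gives $e_i(\bar m)+\bar s(\nabla e_i)/10\le\tau$, and centrality yields the second inequality.

For a light index, use $V_i/(T-1)\le8\tau$. For a packet, use $\tau\le V_i/(4T)$ and sum over $J$, noting that $\bar s$ is a norm. ∎

The next two lemmas show that $\Phi$ never decreases within a round. The first also shows that $\bar x$ is central at the start of every round.

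**Lemma 3.** *Consider one iteration of Steps 1–3 of Algorithm 2. Let $q_0\le q_1$ be the values of $\min Q$ before and after Step 2. The iteration raises $\Phi$ by at least*
$$q_1-q_0+\tfrac12TL^{-3}\hat s(v),$$
*and this would remain true if Step 2 were stopped early. When $z$ is returned, $\psi(z)\le\mu+L^{-8}$, the point $x(z)$ is central for $\pi$, and $\hat s$ is within a factor $2$ of $s$.*

*Proof.* We have $Q=\max_v\mathcal L(\cdot,v)$ over the feasible $v$, so the minimax theorem gives $\min\mathcal L(\cdot,v)=q_1$ for the chosen $v$. After the tilt, therefore,
$$\mu=q_1-T\langle v,\bar x-\hat m\rangle+TL^{-3}\hat s(v).$$
Before the iteration we had $\mu\le q_0$. By Lemma 10(d),
$$H(\theta+v)-H(\theta)=-\log\mathbb E_\pi e^{\langle v,Y-\bar x\rangle}\ge\langle v,\bar x-\hat m\rangle-CL^{-4}\hat s(v).$$
These relations give the stated increase.

At the end of Step 2,
$$q_1\le\mathcal L(z,v)\le Q(z)\le q_1+11\xi .$$
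The new $\psi$ differs from $\mathcal L(\cdot,v)$ by a constant, so $\psi(z)\le\mu+11\xi$. Let $u=\|x(z)-\hat m\|_\circ$. If $u\ge L^{-3}$, then
$$T\big(L^{-4}-\hat s(v)\big)(u-L^{-3})\le Q(z)-\mathcal L(z,v)\le11\xi .$$
Hence $u\le2L^{-3}$ on return. By Lemma 10(d), the last tilt changes $\langle w,m\rangle$ and $s(w)$ by at most $CL^{-4}s(w)$. This proves the remaining claims. ∎

**Lemma 4.** *Absorbing a packet found after $k$ indices raises $\Phi$ by at least*
$$\frac{\lambda V}2\ \ge\ \frac12\max\Big\{L^{-3},\ \frac{kd}{nTL^5}\Big\}.$$
*At all times, $A(x^*)+W(x^*)\le d$.*

*Proof.* Under (U1), let $z^\circ$ minimize the $d$-strongly convex function $\psi$. Lemma 3 gives $\|z-z^\circ\|\le\sqrt{2L^{-8}/d}\le V/8$. Since $\|w\|\le2$ and $\lambda\le L^{-3}dV$, the value $\mu$ rises by at least
$$\min_u\Big\{\tfrac d2\|u-z^\circ\|^2+\lambda e(u)\Big\}\ge\tfrac34\lambda V-\frac{2\lambda^2}d\ge\frac{\lambda V}2 .$$

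Under the other two rules, $\lambda\le T/(L^3V)$. For a singleton this follows from $V<\sqrt{T/d}$. For a larger packet it follows from $V\le2\delta/d$ and $\lambda\le d/\Delta$. Write $s=s(w)$.

Under (U2), we have $Ts\le200LV$ and $\lambda s\le200L^{-2}$. The function $\psi$ rises everywhere by at least $\lambda e(\bar x)$. By centrality of $x(z)$ and Lemma 10(d), $H$ rises by at least
$$\lambda\langle w,x(z)-\bar x\rangle-\lambda L^{-2}s-C\lambda^2s^2 .$$
Since $e(\bar x)+T\langle w,x(z)-\bar x\rangle=V$, the potential rises by at least $\lambda V(1-C/L)$.

Under (U3), we have $s\ge50LV/T$ and $e(x(z))\ge0$. By centrality and Lemma 10(a), $e(Y)\ge s/20\ge2LV/T$ with $\pi$-probability at least $1/4$. As $\lambda LV/T\le1$, the value $H$ rises by at least $\lambda LV/(8T)$. Thus $\Phi$ rises by at least $\lambda LV/8$.

In all cases,
$$\lambda V=L^{-3}\min\big\{dV/\delta,\ \max\{T,\sqrt{Td}\,V\}\big\}.$$
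This is at least $L^{-3}$ because $V\ge\delta/d$. The choice of $T$ ensures $\max\{T,\sqrt{Td}\,\delta\}\ge d/T$. With $V\ge\delta k/(nL^2)$ and $k\le n$, this gives $\lambda V\ge kd/(nTL^5)$.

Finally, packets are disjoint, and each adds at most $(d/\Delta)\sum_{i\in J}D_i(x^*)$ to $A(x^*)+W(x^*)$. ∎

We now bound the potential and the error of the sampled cuts.

**Lemma 5.** *With high probability, the following hold during the first $TL^5$ rounds.*

*(a) For every $\theta'$, we have $H(\theta')\le\bar H+2$ and $\langle\theta',x^*-\bar x\rangle+T(H(\theta')-\bar H)\le Cd$.*

*(b) Every sampled cut satisfies*
$$\hat g_z(z)\ge(1-L^{-3})g_z(z)-\delta,\qquad \hat g_z(x^*)\le(1-L^{-3})g_z(x^*)+4\delta\le D^*+4\delta .$$
*Hence $M(x^*)\le\beta P^*+Cd$, and $\Phi\le\beta P^*+Cd\le CdL^3$ whatever the value of $\theta$.*

*(c) Step 5 lowers $\Phi$ by at most $CdL^3/T$. The total increase of $\Phi$ within rounds is at most $dL^9$.*

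*Proof.* (a) By Lemmas 2 and 10(b), each term added to $W$ in this round is nonzero with $\bar\pi$-probability at most $e^{-cL}$. There are at most $n$ such terms, so $\bar\pi(W\ne\bar W)\le1/10$. Lemma 11(a) then gives
$$e^{\bar H-H(\theta')}=\mathbb E_{\bar\pi}\,e^{\langle\theta'-\bar\theta,Y-\bar x\rangle-(W-\bar W)(Y)}\ge\tfrac14-\tfrac1{10}\ge e^{-2}.$$
Next, note that
$$\langle\theta',x^*-\bar x\rangle+TH(\theta')=-T\log\int_Ke^{\langle\theta',y-x(x^*)\rangle-W(y)}\,dy .$$
Restrict the integral to $y=(1-1/T)y'+x^*/T$ with $y'\in K$. There $W(y)\le W(y')+d/T$. The right side is therefore at most
$$-Td\log(1-1/T)+d+TH\big((1-1/T)\theta'\big)\le3d+2T+T\bar H .$$

We prove (b) and (c) together, by induction on the round.

(b) Initially $\Phi\ge0$. By (c) for the earlier rounds, $\Phi=\mu\ge-CdL^8$ at the start of this round. By (b) for the earlier rounds,
$$-\langle\bar\theta,x^*-\bar x\rangle\le M(x^*)-\mu\le CdL^8 .$$
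So $U=\bar W-\langle\bar\theta,\cdot\rangle$ satisfies $U(x^*)\le U(\bar x)+CdL^8$. Lemma 11 yields $|\langle w,x^*-\bar x\rangle|\le CdL^8\bar s(w)$ for all $w$. By Lemma 2, each light index has $|e_i(x^*)|\le CdL^8\tau$. It also has $0\le e_i(z)\le4T\tau$.

A sum $X$ of independent variables in $[0,B]$ satisfies
$$\Pr\big(|X-\mathbb EX|>L^{-3}\mathbb EX+\delta\big)\le2e^{-cL^{-3}\delta/B}.$$
We use this with $B=CdL^8\Gamma\tau=CdL^{11}\delta/\Gamma$. Applied to the values at $z$, it gives the first inequality.

At $x^*$, write $g_z(x^*)=a_+-a_-$ by separating the positive and negative terms. Then $a_+\le D^*\le\Delta$. Applying the bound to each part gives
$$\hat g_z(x^*)\le(1+L^{-3})a_+-(1-L^{-3})a_-+2\delta\le(1-L^{-3})g_z(x^*)+4\delta .$$
The bounds on $M(x^*)$ and $\Phi$ follow from Lemma 4 and (a).

(c) Let primes denote values just after Step 5, where a new round begins. Put $a=\langle\theta,x(z)-\bar x\rangle$. Then $\mu'=\mu-a$ and $\bar H'=H(\theta)+a$. Also $z-x(z)=(T-1)(x(z)-\bar x)$. Lemma 3 and (a) give
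$$M(z)+(T-1)a\le\mu'+1,\qquad \bar H'\le\bar H+a+2,\qquad \Phi'\ge\Phi-a-2T.\tag{5}$$
The new iterate is central, so (a) applies to it. Using also $M\ge0$, we get
$$\mu'\le\beta P^*+Cd,\qquad a\le CdL^3/T.\tag{6}$$
As $T\le9d/T$, this bounds the decrease. The total increase is at most $CdL^3+TL^5\cdot CdL^3/T\le dL^9$. ∎

**Lemma 6.** *The first $TL^5$ rounds use at most $nTL^C$ calls.*

*Proof.* Probes, completed scans and evaluations of $P$ cost $O(nL)$ calls per round. By Lemmas 4 and 5(c), interrupted scans cost $O(nTL^{14})$ in total, and there are at most $2dL^{12}$ packets. By Lemma 3, Algorithm 2 makes at most $dL^C$ iterations in total.

We next count the cuts in one execution of Step 2. Let $Z=\int_{\mathcal B}e^{-dQ/\xi}$. If the step repeats, the updated $Q$ exceeds $q+11\xi$ on a halfspace through $z$. That halfspace has mass at least $1/4$ under the old density, by Lemma 11(a). By Lemma 10(c) and Markov's inequality, the old $Q$ exceeds $q+10\xi$ on mass at most $1/10$. Each repetition therefore multiplies $Z$ by at most $0.95$.

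Compare the initial $Q_0$ with any later $Q_1$, and let $q_0,q_1$ be their minima. On $\mathcal B$,
$$Q_1-Q_0\le\beta\Gamma(\Delta+4n)\le e^L .$$
Let $z_1$ minimize $Q_1$, and set $t=\xi e^{-L}/d$. Convexity gives, for $u\in\mathcal B$,
$$Q_1\big((1-t)z_1+tu\big)\le Q_0(u)+q_1-q_0+te^L .$$
Hence $Z_1/Z_0\ge t^d e^{-d(q_1-q_0)/\xi-1}$. Lemmas 3 and 5 give $q_1-q_0\le dL^9$, so the step repeats at most $(dL)^C$ times.

For the sampler, suppose that $U=W-\langle\theta,\cdot\rangle$ is $\Lambda$-Lipschitz with $\Lambda\ge1$. Then $\{y\in K:U(y)\le\min_KU+2\}$ contains a ball of radius $\epsilon/(16\Lambda)$. By Lemma 11(b), $s(w)\ge c\epsilon\|w\|/(d\Lambda)$. Thus a tilt has $\|v\|\le Cd\Lambda/\epsilon$, while a packet adds at most $2d/\epsilon$ to $\Lambda$. So $\log\Lambda$ grows by $O(L)$ per update and stays below $(dL)^C$.

By Lemma 12, the total number of samples, separation queries, scans and cuts is at most $(dL)^C$. This exponent does not depend on $C_1$, so the total is at most $\Gamma$. Separation queries then cost at most $n$ calls.

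It remains to bound $|E|$. Probes add at most $\Gamma^3$ indices each, by Lemma 1. A packet has at most $\Gamma^2$ elements, since each surprise exceeds $4T\tau$. Hence $|E|\le2\Gamma^4$. Each cut costs $|E|+|R|=O(n/\Gamma)$ calls, so all cuts together cost $O(n)$. ∎

**Lemma 7.** *If the surprises at a target have $\sum V_i>2\delta$, then with high probability its scan finds a packet.*

*Proof.* A surprise with $V_i\ge\delta$ is a packet whenever it is seen, so assume there is none. Put $k_u=\min\{n,\lfloor nL^2u/\delta\rfloor\}$. Split the surprises with $V_i\ge\delta/d$ into at most $L$ dyadic classes $[u,2u)$ with $u\ge\delta/d$.

Suppose that some class has total at least $\delta/L$. It then has at least $\delta/(2uL)$ members. One of them is among the first $k_u$ indices except with probability $e^{-L/4}$, and it forms a packet.

Otherwise the surprises below $\delta/d$ total more than $\delta$. By the Chernoff bound for sampling without replacement, those among the first $k_{\delta/d}$ indices total at least $\delta/d$ with high probability. Some subset of them has total in $[\delta/d,2\delta/d]$ and is a packet. ∎

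**Proof of Theorem 1.** If $n<\Gamma^5$, a cutting-plane method uses $O(ndL)=(dL)^{O(1)}$ calls. Suppose now that $n\ge\Gamma^5$.

*A phase ends within $TL^5$ rounds.* Consider Step 5, in the notation of (5). By (2), convexity of $h$ and Lemma 7,
$$P(x(z))\le(1-1/T)P(\bar x)+\big(h(z)+g_z(z)+2\delta\big)/T .$$
By Lemma 5(b), (5) and (6),
$$\beta\big(h(z)+g_z(z)\big)\le(1+2L^{-3})M(z)+2d\le\mu'-(1+2L^{-3})(T-1)a+Cd .$$
Let $\nu=(1+2L^{-3})(1-1/T)\le2$, and define
$$\Psi=\beta\big(P(\bar x)-P^*\big)+\nu\big(\bar H+\log\operatorname{vol}K+4d\big).$$
The first term is nonnegative by (1). So is the second, because Lemma 11(a) bounds the exponent in $\bar H$ by $4d$. Let $G=\beta P(\bar x)-\mu'$ be the quantity tested in Step 6. The inequalities above and $\bar H'\le\bar H+a+2$ give
$$\Psi'\le\Psi-(G-Cd)/T .$$
By (6), $G\ge\beta(P(\bar x)-P^*)-Cd$. If the phase continues, then also $G>Ld$, and so
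$$\Psi'\le\Psi-\frac1{4T}\max\big\{Ld,\ \beta(P(\bar x)-P^*)\big\}.\tag{7}$$

Initially $\bar H=-\log\operatorname{vol}K$ and $\Psi\le6\beta n+8d\le e^L$. During the first $8TL$ rounds, (5) and (6) bound the second term of $\Psi$ by $CdL^4$. While $\Psi$ exceeds twice this bound, (7) multiplies it by at most $1-1/(8T)$. Hence $\Psi\le CdL^4$ within $8TL$ rounds. After that, (7) allows only $CTL^3$ further rounds.

*The output is a certificate of scale $\Delta/2$.* At termination $G\le Ld$. By (1) and (6),
$$S(x_{\rm out})-S(x^*)\le2L\delta\le\Delta/2 .$$
We also have $\mu'\ge\beta P^*-Ld$. Evaluate the $p$-averaged estimate function at $x^*$. Lemmas 4 and 5(a) give
$$\sum_kp_k\big(D^*+4\delta-\hat g_k(x^*)\big)\le2L\delta ,$$
where $\hat g_k$ ranges over the pieces of $\hat D$. The summands are nonnegative by Lemma 5(b). With probability at least $1-2/L$, the chosen piece therefore has $\hat g_k(x^*)\ge D^*-\Delta/L$. By Lemma 5(b), its full cut satisfies $g_k(x^*)\ge D^*-2\Delta/L$.

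Each new $\ell_i$ is either the old one or a linearization of $f_i$, and computing them takes one pass. They satisfy
$$\sum_i(f_i-\ell_i)(x^*)=D^*-g_k(x^*)\le\Delta/2 .$$

There are $O(\log(2/\epsilon))$ phases, each failing with probability $O(1/L)$. The total failure probability is $O(1/C_0)\le1/3$. In every phase,
$$T\le2+\min\big\{\sqrt d,\ L^2\big(d/(n\epsilon)^2\big)^{1/3}\big\}.$$
Lemma 6 now gives the stated number of calls. Stopping the algorithm at that budget makes the bound hold on every run. ∎

## Appendix B. Omitted Proofs from Section 4

The components (4) are convex, nonnegative and $1$-Lipschitz. The point $x^*=b\sum_\alpha v_\alpha$ has norm $1$, satisfies $\omega(x^*)\le r$, and makes every link nonpositive. Hence $\min S=0$. By (3), there are at most $d/2\le n/2$ labels, and $\kappa\le1$.

Fix the random bits of an algorithm that makes at most $N=nT/40$ calls. We compare the true oracle with an *ideal* one, which keeps a set $I$ of revealed labels, initially empty. The first unrevealed label of a chain is its *frontier*. A call to component $\iota(\alpha)$ reveals $\alpha$ if $\alpha$ is a frontier. The call is then answered using $\tilde f_i$, obtained from (4) by replacing $\omega$ with $\omega_I$ and deleting the unrevealed links.

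**Lemma 8.** *With probability at least $14/15$, the true and ideal runs coincide, and the output $\hat x$ satisfies $|\langle v_\alpha,\hat x\rangle|\le\kappa\,\omega(\hat x)$ for all unrevealed $\alpha$.*

*Proof.* Let $\Pi$ be the orthogonal projection onto the complement of the revealed vectors. Then $\omega_I(y)\ge\|\Pi y\|$ for all $y$.

In an ideal call, let $y$ be either the query point or the proximal point. Each comes with a distinguished subgradient of $\tilde f_i$: the one of least norm in the first case, and one certifying optimality in the second. This subgradient is a convex combination of subgradients of the active pieces, in which the wall is represented by a single vector $u_y\in\partial\omega_I(y)$. If the wall is inactive, or if $y=\hat x$, choose any $u_y\in\partial\omega_I(y)$.

Given $\iota$, the ideal run depends only on the revealed vectors. Conditionally on them, each unrevealed $v_\alpha$ is uniform on the unit sphere of a subspace of dimension at least $d/2$. Each of the inequalities
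$$|\langle v_\alpha,u_y\rangle|\le\kappa,\qquad |\langle v_\alpha,y\rangle|\le\kappa\|\Pi y\|$$
therefore fails with probability at most $2e^{-\kappa^2d/4}$. By a union bound, all of them hold with probability at least $14/15$.

On this event $u_y$ is feasible in the definition of $\omega$. Thus $\omega(y)=\omega_I(y)$ and $u_y\in\partial\omega(y)\subseteq\partial\omega_I(y)$. Suppose that the queried component has a deleted link $\phi_{t,a}$. Then $(t,a)$ was not a frontier, so $t\ge2$ and both of its vectors are unrevealed. Consequently
$$\phi_{t,a}(y)\le\kappa\,\omega(y)-2\kappa r<\max\{0,\omega(y)-r\}.$$
It follows that $f_i(y)=\tilde f_i(y)$, and that $\partial f_i(y)$ is a subset of $\partial\tilde f_i(y)$ containing the distinguished subgradient. The two oracles therefore give the same answers. ∎

**Lemma 9.** *With probability at least $2/3$, the output satisfies $S(\hat x)\ge\frac1{24}\sqrt{j/T}$.*

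*Proof.* Call a label *fast* if the ideal run reveals it within $n/20$ calls of its becoming a frontier. Fix a label $\alpha$, and condition on all the vectors and on all other values of $\iota$. Then $\iota(\alpha)$ is uniform on at least $n/2$ indices. Until $\alpha$ is revealed, the run agrees with the run in which it is never revealed, and that run does not depend on $\iota(\alpha)$. Hence $\alpha$ is fast with probability at most $1/10$.

A chain that is fully revealed within $N$ calls has at least $T/2$ fast labels. By Markov's inequality this has probability at most $1/5$. Applying the inequality again, at least $j/4$ chains are unfinished with probability at least $11/15$. This event and that of Lemma 8 hold together with probability at least $2/3$.

For an unfinished chain $a$, put $S_a=\sum_tf_{\iota(t,a)}(\hat x)$. Then $S_a\ge(\omega(\hat x)-r)_+$. Telescoping the links gives
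$$S_a\ge\tfrac12\big(b-\kappa\,\omega(\hat x)\big)-2(T-1)\kappa r\ge\frac b2-2T\kappa r-\frac{S_a}2 .$$
By (3), $2T\kappa r\le b/4$, so $S_a\ge b/6$. Summing over the unfinished chains gives $S(\hat x)\ge jb/24$. ∎

**Proof of Theorem 2.** For a small constant $c$, take
$$T=\Big\lfloor c\min\Big\{\Big(\frac{d}{L_0n^2\epsilon^2}\Big)^{1/3},\sqrt{\frac d{L_0}}\Big\}\Big\rfloor,\qquad j=\lceil625\,n^2\epsilon^2T\rceil .$$
Suppose that $T\ge1$. Then $T^2j\le625n^2\epsilon^2T^3+T^2$, so (3) holds. Also $\frac1{24}\sqrt{j/T}>n\epsilon$. By Lemma 9, more than $nT/40$ calls are needed, which proves the bound.

If $T=0$, it suffices to prove a bound of $\Omega(\min\{n,\epsilon^{-2}\})$, and a standard argument does so. Let $\epsilon'=\max\{\epsilon,n^{-1/2}\}$. At least one call is always needed, so assume $\epsilon'\le1/20$. Take $f_i(x)=s_ix_1$, where the $s_i$ are independent signs whose common mean is $10\epsilon'$ or $-10\epsilon'$ with equal probability.

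By Chebyshev's inequality, with probability at least $0.98$ the average of the $s_i$ has the sign of the mean and exceeds $\epsilon$ in absolute value. An $\epsilon$-accurate point then reveals that sign. Each call reveals a single $s_i$, so Pinsker's inequality shows that $\Omega(1/\epsilon'^2)$ calls are needed. ∎

## Appendix C. Log-Concave Distributions

Let $\pi\propto e^{-U}$, where $U$ is convex and continuous on a convex body and infinite outside it. Let $Y\sim\pi$.

**Lemma 10.** *For $w\ne0$ and $u\ge0$:*

*(a) $\Pr(\langle w,Y-m\rangle\ge u\,s(w))\ge1/e-u$.*

*(b) $\Pr(|\langle w,Y-m\rangle|\ge u\,s(w))\le e^{1-u}$.*

*(c) $\mathbb E\,U(Y)\le\min U+d$.*

*(d) If $s(v)\le c$, then $\log\mathbb E e^{\langle v,Y-m\rangle}\le Cs(v)^2$. Tilting $\pi$ by $e^{\langle v,\cdot\rangle}$ changes $\langle w,m\rangle$ and $s(w)$ by at most $Cs(v)s(w)$.*

*Proof.* A log-concave real random variable with mean $0$ and variance $1$ is nonnegative with probability at least $1/e$, has density at most $1$, and has the tail bound in (b) (Lovász and Vempala, 2007, Lemmas 5.4, 5.5 and 5.7). This gives (a) and (b).

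For (c), normalize so that $\min U=U(0)=0$. By convexity, $t^d\int e^{-tU}=\int e^{-tU(y/t)}dy$ is nondecreasing in $t$. Differentiate at $t=1$.

For (d), put $X=\langle v,Y-m\rangle$. By (b), $1\le\mathbb Ee^X\le1+Cs(v)^2$ and $\mathbb E(e^X-1)^2\le Cs(v)^2$. Also $\mathbb E\langle w,Y-m\rangle^4\le Cs(w)^4$. The Cauchy–Schwarz inequality now bounds the changes in the first two moments. ∎

**Lemma 11.** *Let $x$ be central for $\pi$.*

*(a) Every closed halfspace containing $x$ has mass greater than $1/4$, and $U(x)\le\min U+4d$.*

*(b) If $U(y)\le\min U+B$, then $|\langle w,y-x\rangle|\le C(d+B)s(w)$ for all $w$.*

*Proof.* The first claim in (a) follows from Lemma 10(a). The closed convex set $\{U\le\min U+4d\}$ has mass at least $3/4$ by Lemma 10(c). No halfspace can separate $x$ from it, so it contains $x$.

For (b), the slab $\{|\langle w,\cdot-m\rangle|\le2s(w)\}$ has mass at least $3/4$. Let $t=1/(10(d+B))$. The image of the slab under $u\mapsto(1-t)u+ty$ has mass at least $\frac34(1-t)^de^{-tB}>\frac14$. It therefore meets the slab, which gives $t|\langle w,y-m\rangle|\le4s(w)$. ∎

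**Lemma 12** (Lovász and Vempala, 2006, 2007). *Let $K\subseteq\mathcal B$ be a convex body that is given by a separation oracle and contains a ball of radius $\rho$. Let $U$ be a known convex function that is $\Lambda$-Lipschitz on $K$, with $\Lambda\ge1$. One can sample within total variation distance $\zeta$ of $\pi\propto e^{-U}1_K$ using $\operatorname{poly}(d,\log(\Lambda/(\rho\zeta)))$ oracle queries, evaluations of $U$ and arithmetic operations. Moreover, $\operatorname{poly}(d,1/\eta,\log(1/\zeta))$ exact samples estimate the mean and covariance to relative accuracy $\eta$, in the norm given by the covariance, with probability $1-\zeta$.*

The interior starting point that the sampler needs is found by the ellipsoid method. We use the lemma with $\zeta=e^{-L}$.

## Appendix D. Computational Considerations

The functions $h$, $\hat D$, $A$ and $W$ are built from at most $(dL)^{O(1)}$ affine functions, and each oracle answer is processed with $O(d)$ operations. Apart from sampling, the remaining tasks are to compute $\mu$, $q$, $v$ and $p$. These are explicit convex or convex-concave programs of size $(dL)^{O(1)}$.

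The proofs assume that these programs are solved exactly, which costs no oracle calls. Solving them to value accuracy $e^{-L}$ instead changes each inequality in which they appear by $O(e^{-L})$, and the slack in Appendix A absorbs this. In the real-number model, VREDA therefore uses $O(d)$ operations per call, plus $(dL)^{O(1)}$ operations in total.
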